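# Isomorphism Testing for Lattices in Single-Exponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The lattice isomorphism problem asks whether two Euclidean lattices of rank $n$ are isometric. It is at least as hard as graph isomorphism, and Haviv and Regev solved it in time $n^{O(n)}$. We prove that it can be solved deterministically in time $2^{O(n)}$, up to a factor polynomial in the input length. Our algorithm also computes a canonical form of the lattice and generators of its automorphism group. As a consequence, congruence of finite point sets in $\mathbb Q^d$ can be tested in time $2^{O(d)}$ times a polynomial. We obtain the result by combining an isomorphism-invariant decomposition of lattices, which rests on bounds for spherical codes, with towers of subgroups of small index.

## 1 Introduction

A *lattice* $L$ of rank $n$ is the set of integer combinations of $n$ linearly independent vectors of a Euclidean space. It is given by the Gram matrix of these vectors, which we assume to be rational and of bit length $b$. Two lattices are *isomorphic* if a linear isometry between their spans maps one onto the other. For Gram matrices $Q$ and $Q'$, this means that $Q'=U^{\mathsf T}QU$ for some $U\in GL_n(\mathbb Z)$. A *canonical form* assigns to each lattice one of its Gram matrices, so that isomorphic lattices receive the same matrix.

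Graph isomorphism reduces to lattice isomorphism [10], and the presumed hardness of the latter underlies recent cryptographic schemes [5, 8]. Practical methods include the backtracking algorithm of Plesken and Souvignier [19] and the canonical form of Dutour Sikirić et al. [9].

Shortest and closest vectors can be found in time $2^{O(n)}$ [18]. For isomorphism of arbitrary lattices, the best bound known to us is $n^{O(n)}$, due to Haviv and Regev [14]. Their algorithm lists all isomorphisms, of which $\mathbb Z^n$ has $2^nn!$, and their work leaves open whether the decision problem can be solved in time $2^{O(n)}$. This is known for special lattices, such as rotations of $\mathbb Z^n$ [5]. One can also reduce the problem to isomorphism of graphs with $N=2^{O(n)}$ vertices, but even the recent $N^{O(\log N)}$ algorithm [13] then gives only $2^{O(n^2)}$. For congruence of point sets in $\mathbb Q^d$, Arvind and Rattan [2] obtained the parameter dependence $d^{O(d)}$.

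**New contribution.** We compute a canonical form and the automorphism group of any lattice in deterministic time $2^{O(n)}b^{O(1)}$. This settles the above question, and improves the bound for point sets to $2^{O(d)}$.

In outline, our plan resembles the isomorphism test for $T$-graphs by Ağaoğlu Çağırıcı and Hliněný [1]. They decompose a graph in an isomorphism-invariant way, without knowing its representation. They then take the product of the groups of the pieces, and cut it down by Babai's tower of groups [3] until it respects the attachments between the pieces.

Our pieces are a sublattice and the projection along it. A lattice need not have any invariant subspace, so we construct an invariant *family* of $2^{O(n)}$ subspaces instead (Section 2). Informally, we repeatedly fix a short vector and pass to its nearest neighbours. After $k$ steps, the remaining points form a spherical code with inner products at most $1/k$, apart from clusters of low dimension. Such codes shrink so quickly that all choices together cost only $O(n)$ bits. Section 3 develops the group computations which handle the attachments, and Section 4 puts the two parts together.

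Several ingredients are classical. Passing to nearest neighbours is the construction of derived spherical codes [6, 7]. Haviv and Regev [14] also use the spans of shortest vectors as invariant levels. Our recursions on groups are linear analogues of Luks's algorithms for coset intersection and hypergraph isomorphism [17], in the canonization form of [4, 20].

The symbol (\*) marks statements which are proved in the Appendix.

## 2 Structure and decomposition of lattices

In this section, we extract from a lattice an invariant family of subspaces. Each of them either splits the lattice into two parts of comparable rank, or is small and controls the rest of the lattice. Throughout, $n_0$ is a sufficiently large absolute constant and logarithms are binary. A computation is *fast* if it takes time $2^{O(n)}$ times a polynomial in the length of its data.

**Structure of lattices.** Let $V$ be the rational span of $L$. All subspaces are rational. For a subspace $A$, let $\pi_A$ be the orthogonal projection onto $A^\perp$. Then $L\cap A$ and $\pi_A(L)$ are lattices of ranks $\dim A$ and $n-\dim A$. We write $\lambda_1(L)$ for the length of a shortest nonzero vector.

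A nonzero $v\in L$ is *relevant* if $\langle u,v-u\rangle<0$ for all $u\in L\setminus\{0,v\}$. Any other nonzero vector is a sum of two shorter ones. Hence every vector is a sum of relevant vectors which are no longer than itself. The set $\mathrm{Vor}(L)$ of relevant vectors therefore generates $L$ and contains all shortest vectors. It has fewer than $2^{n+1}$ elements.

**Theorem 2.1 (Micciancio and Voulgaris [18]).** *The set $\mathrm{Vor}(L)$, and a vector of $L$ closest to a given rational point, can be computed deterministically and fast.*

Two closest vectors cannot be congruent modulo $2L$, since their midpoint would be closer. So there are at most $2^n$ of them, and all can be found fast by treating each class modulo $2L$ separately.

A subspace is *thin* if its dimension is less than $n/3$, *fat* if its dimension is greater than $2n/3$, and *balanced* otherwise. We use the same words for a set of vectors, according to its span. A thin subspace $B$ is *rigid* if $B^\perp$ is spanned by the vectors $v\in\pi_B(L)$ satisfying
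$$2|v|<\lambda_1(L\cap B^\perp).\tag{1}$$
For a rigid $B$, let $X_B$ consist of those $y\in L$ which are shortest in $y+(L\cap B)$, and for which $\pi_B(y)$ is a relevant vector of $\pi_B(L)$ satisfying (1).

**Lemma 2.2.** *If $B$ is rigid, then $X_B$ has size $2^{O(n)}$ and can be computed fast, $B\cup X_B$ spans $V$, and the orthogonal projection onto $B$ is injective on $X_B$. An automorphism of $L$ which fixes $B$ pointwise is the identity.*

*Proof.* The first three claims follow from the preceding facts. Two vectors of $X_B$ with the same projection onto $B$ differ by a vector of $L\cap B^\perp$. By (1), this vector is shorter than $\lambda_1(L\cap B^\perp)$, and so it is zero. An automorphism fixing $B$ pointwise permutes $X_B$ and preserves the projections onto $B$. Hence it fixes $X_B$ pointwise too. ∎

We also need two bounds on spherical codes. The first is a crude form of the Kabatiansky–Levenshtein bound [16]. Sharper forms of the second are known from Balla's work on Tietäväinen's conjecture. We claim no novelty for either.

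**Lemma 2.3 (\*).** *Suppose that $N$ unit vectors in $\mathbb R^n$, $n\ge3$, have pairwise inner products at most $\alpha>0$.*

a) *If $\alpha\le1/6$, then $\log N\le(32\alpha^2n+3)\log(1/\alpha)$.*

b) *If $\alpha\le(4n)^{-2/3}$, then $N\le6n$.*

**Decomposing lattices.** The following procedure branches over all the choices it meets. To *test* a set means the following: if its span is balanced, we output this span and end the current branch. A set which survives a test is thus thin or fat.

**Procedure 2.4.** Given a lattice $L$ of rank $n\ge n_0$, we compute the family $\mathcal F(L)$ of all subspaces output on the branches below. Start with $A:=0$.

1. Let $S$ be the set of shortest nonzero vectors of $\pi_A(L)$, and test $S$. If $S$ is thin, add its span to $A$, test $A$, and repeat this step. Otherwise, let $\lambda$ be the length of the vectors of $S$, and put $m:=2n$.

2. If $m\le24$, branch over all linearly independent subsets of $S$ of size $\lceil n/3\rceil$, **output** the span, and end.

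3. Put $k:=\lceil64(n/m)^{3/4}\rceil$ and $S_0:=S$. For $i=0,\dots,k$, let $r_i$ be the least $r$ such that some ball $\{y\in S_i:|y-x|\le r\}$ with $x\in S_i$ is not thin. If $i<k$, branch over all centres $x$ of such balls of radius $r_i$ and test the ball. Then put
$$S_{i+1}:=\{y\in S_i:|y-x|=r_i\}$$
and test $S_{i+1}$.

4. For $y\in S_k$, call $C(y):=\{z\in S_k:|z-y|<r_k\}$ a *cluster*. For $J\subseteq S_k$, let $A_J$ be spanned by $A$ and the clusters $C(y)$ with $y\in J$. Put
$$d_j:=\max_{|J|\le j}\dim A_J,\qquad g:=\lceil m/20\rceil.$$
Take the least $j\ge0$ such that $d_j\ge n/3$ or $d_{j+1}<d_j+g$. Branch over all $J$ with $|J|\le j$ and $\dim A_J=d_j$, put $A:=A_J$, and test $A$.

5. While $\lambda_1(\pi_A(L))<\lambda/2$, let $U$ be the span of the shortest vectors of $\pi_A(L)$, and test $U$. If $U$ is fat, **output** $U^\perp$ and end. Otherwise add $U$ to $A$ and test $A$.

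6. Put $S:=\pi_A(S_k)$, test $S$, put $m:=m/2$, and return to Step 2.

Every cluster is thin, by the choice of $r_k$. A sum of two thin subspaces is never fat. Since $A$ grows by one thin set at a time and is tested on reaching dimension $n/3$, it is thin on every continuing branch. In Step 3, the set $S_{i+1}$ is a fat ball minus a thin open ball. So it is not thin, and it is fat if the branch continues. The same holds for $S$ in Step 6, which is the projection of a fat set along a thin subspace.

**Lemma 2.5.** *Whenever Step 2 is entered, $S$ is a fat subset of $\pi_A(L)$, its vectors have length at most $\lambda$, and $|S|\le n2^m$.*

*Proof.* Only the bound on $|S|$ remains to be shown. Initially $|S|\le3^n$, by comparing volumes. Consider one pass through Steps 3–6, so $24<m\le2n$.

Since $S_{i+1}\subseteq S_i$, we have $0<r_0\le r_1\le\dots\le r_k$. We claim that, for $i\ge1$, the set $S_i$ lies on a sphere whose radius $R_i$ satisfies
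$$\alpha_i:=1-\frac{r_i^2}{2R_i^2}\le\frac1{i+1}.$$
Here $\alpha_i$ is the cosine of the angle subtended by a chord of length $r_i$.

For $i=1$, take $R_1=r_0\le r_1$. For the induction step, the points of the $i$-th sphere at distance $r_i$ from $x$ lie on a sphere of radius $R_{i+1}$, where
$$R_{i+1}^2=R_i^2(1-\alpha_i^2)=r_i^2(1+\alpha_i)/2.$$
This is positive because $S_{i+1}$ has at least two points. From $r_{i+1}\ge r_i$ we get $\alpha_{i+1}\le\alpha_i/(1+\alpha_i)\le1/(i+2)$, as claimed.

Take a maximal subset $D\subseteq S_k$ with pairwise distances at least $r_k$. Its clusters cover $S_k$. Seen from the centre of the last sphere and normalized, its points have inner products at most
$$\alpha:=(m/n)^{3/4}/64.$$
If $m<n^{1/10}$, then $\alpha\le(4n)^{-2/3}$, and Lemma 2.3(b) gives $|D|\le6n$. Otherwise we use $32\alpha^2n=m\alpha^{2/3}/8$ and $\alpha^{2/3}\log(1/\alpha)\le1$. For $n\ge n_0$, Lemma 2.3(a) gives
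$$\log|D|\le m/8+3\log(64n)\le m/4.$$
In both cases $|D|\le6n2^{m/4}$.

The branch survived Step 4, so $d_{j+1}<d_j+g$. Hence, for the final $A$, every projected cluster $\pi_A(C(y))$ spans at most $g-1<m/20$ dimensions. Its points have length at most $\lambda$, and by Step 5 their pairwise distances are at least $\lambda/2$. Comparing volumes, there are at most $5^{m/20}\le2^{m/8}$ of them. Thus
$$|\pi_A(S_k)|\le6n2^{3m/8}\le n2^{m/2}.\qquad∎$$

**Theorem 2.6.** *The family $\mathcal F(L)$ is nonempty, has size $2^{O(n)}$, and can be computed fast. Each of its members is balanced or rigid. Every isomorphism $L\to L'$ maps $\mathcal F(L)$ onto $\mathcal F(L')$.*

*Proof.* Each step refers only to the lattice and its inner product, and follows all available choices. This gives the last claim. Every branch ends with an output, so the family is nonempty.

Every output is balanced, except for the subspace $B=U^\perp$ in Step 5. This $B$ is thin and contains $A$. The vectors spanning $U=B^\perp$ belong to $\pi_B(L)$ and are shorter than $\lambda/2$. Let $A_0\subseteq B$ be the value of $A$ at the end of Step 1. A nonzero vector of $L\cap B^\perp$ equals its own projection $\pi_{A_0}$, so its length is at least $\lambda$. Hence $B$ is rigid.

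To count the branches, it suffices to show that the logarithms of the branching factors along any one branch sum to $O(n)$. The successive values of $m$ are $2n,n,n/2,\dots$, and we use Lemma 2.5 for each of them.

- Step 2 contributes $O(n)$ once, since then $|S|\le2^{24}n$.
- Step 3 contributes at most $k(m+\log n)=O(n^{3/4}m^{1/4}+n^{3/4}\log n)$. Summing over $m$ gives $O(n)$.
- In Step 4, let $\delta=d_j-d_0$ be the dimension gained. Minimality of $j$ gives $jg\le\delta$. So $jm\le20\delta$ and $j\le20n/m\le n$. If $j\ge1$, the contribution is at most
$$j\log\frac{en2^m}{j}\le20\delta+\frac{20n}{m}\log\frac{em}{20}.$$
The gains $\delta$ sum to at most $n$, and the last terms sum to $O(n)$.

Each step is fast. In Step 4, we examine only sets $J$ of size at most $j+1$, and their number exceeds the above bound by a factor of at most $|S|+1$. ∎

## 3 Group-computing tools

In this section, a *group* is a subgroup of the automorphism group $\mathrm{Aut}(M)$ of a lattice $M$ of rank $O(n)$, in fixed coordinates. It is given by generators, and it acts faithfully on the $2^{O(n)}$ vectors of $\mathrm{Vor}(M)$. Standard permutation group algorithms [21] are therefore fast. They test membership, compute pointwise stabilizers of invariant subspaces, and merge cosets whose union is a coset. A group acting faithfully on a lattice of rank less than $n_0$ has bounded order.

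Each step in a tower of groups uses the following result.

**Theorem 3.1 (Furst, Hopcroft and Luks [12]).** *Let $\Pi$ be a permutation group of degree $N$, and let $\Pi_1$ be a subgroup given by a membership test. Generators and coset representatives of $\Pi_1$ can be computed with a number of operations and tests polynomial in $N$ and $|\Pi:\Pi_1|$.*

**Splitting a group.** Theorem 2.6 may return a rigid subspace rather than a balanced one. When the group is already known, we can always obtain a balanced one.

A rational representation is *isotypic* if its irreducible constituents over $\mathbb Q$ are all isomorphic. The decomposition into maximal isotypic parts, called *isotypic components*, can be computed in polynomial time [11]. We write $C_G(N)$ for the centralizer of $N$ in $G$.

**Lemma 3.2 (\*).** *Let $Y$ be a rational space of dimension at most $w$, isotypic for a finite group $G\le GL(Y)$. Let $N_1,N_2$ be normal subgroups of $G$ such that $[N_1,N_2]$ is central in $G$, and put $N_0:=N_1\cap C_G(N_2)$. Then $|N_1:N_0|\le w^2$. If $Y$ is isotypic for both $N_0$ and $N_2$, then $C_G(N_1)$ or $C_G(N_2)$ has index $2^{O(w/\log w)}$ in $G$.*

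**Lemma 3.3.** *Given $\Gamma\le\mathrm{Aut}(M)$, where $M$ has rank $w\ge n_0$, we can find fast a subspace of dimension between $w/3$ and $2w/3$ whose stabilizer in $\Gamma$ has index $2^{O(w)}$.*

*Proof.* The words thin, balanced and fat refer to $w$, unless stated otherwise. Take $B\in\mathcal F(M)$. By Theorem 2.6, its stabilizer $\Delta$ has index $2^{O(w)}$. If $B$ is balanced, we are done. Otherwise $\Delta$ acts faithfully on $B$, by Lemma 2.2.

We now descend a tower of subgroups $\Delta$. We maintain $\Delta$-invariant subspaces $Y$ and $Z$ such that $Y$ is fat and the following holds.

> (Z) Every element of $\Delta$ which fixes $Z$ pointwise acts on $Y$ as a central element of $\Delta|_Y$.

Initially $Y$ is the whole space and $Z=B$. Property (Z) is preserved when $\Delta$ or $Y$ shrinks.

At the start, and after each change of $\Delta$, we decompose $Y$ into isotypic components for $\Delta$. If one is fat, it replaces $Y$. If none is, then a sum of some of them is balanced, and we return this sum.

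While $\dim Z\ge n_0$, choose $Z_1\in\mathcal F(M\cap Z)$ and replace $\Delta$ by the stabilizer of $Z_1$. The index is $2^{O(\dim Z)}$. If $Z_1$ is rigid for $M\cap Z$, put $Z:=Z_1$, which preserves (Z) by Lemma 2.2.

Otherwise put $Z_2:=Z\cap Z_1^\perp$ and $G:=\Delta|_Y$. Let $N_i$ be the image in $G$ of the pointwise stabilizer of $Z_i$. Commutators of elements of these two stabilizers fix $Z$ pointwise, so $[N_1,N_2]$ is central by (Z). Compute the group $N_0$ of Lemma 3.2. There are two cases.

- Suppose $Y$ is not isotypic for some $N\in\{N_0,N_2\}$. As $Y$ is isotypic for $G$, the group $G$ permutes the isotypic components of $N$ transitively. Each thus has dimension at most $w/2$, and some sum of them is balanced. This sum has at most $2^w$ images under $\Delta$, and we return it.
- Otherwise, some $C_G(N_i)$ with $i\in\{1,2\}$ has index $2^{O(w/\log w)}$. We find it by running the algorithm of Theorem 3.1 for both values of $i$ in parallel. Replace $\Delta$ by the preimage of $C_G(N_i)$ and put $Z:=Z_i$. This preserves (Z).

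Once $\dim Z<n_0$, replace $\Delta$ by the pointwise stabilizer of $Z$, which has bounded index. Now $\Delta|_Y$ is abelian by (Z), and $Y$ is isotypic. So $\Delta|_Y$ is cyclic, and its order $o$ satisfies $\varphi(o)\le w$, whence $o\le2w^2$. The kernel of $\Delta$ on $Y$ stabilizes every subspace of $Y$, and we return any balanced one.

Each round multiplies $\dim Z$ by at most $2/3$. The logarithms of all the indices therefore sum to $O(w)+O(\log w)\cdot O(w/\log w)=O(w)$. ∎

**Canonizing under a group.** Let a group $\Gamma$ act on a set of objects. To *canonize* $x$ under $\Gamma$ is to compute an object $x^*\in\Gamma x$ and the coset $\{\gamma\in\Gamma:\gamma x=x^*\}$. The object $x^*$ may depend on $\Gamma$, the ambient space and the orbit $\Gamma x$, but not on $x$ itself.

We always encode subspaces in reduced echelon form. We encode groups and cosets by lexicographically least representatives along a stabilizer chain. These encodings are unique. Hence the subspace found in Lemma 3.3 depends only on the group and the lattice, and encoded objects can be compared lexicographically.

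Two standard rules [4] combine canonizations.

- **(R1)** Let $\Gamma'\le\Gamma$ be chosen independently of $x$. For each coset $\Gamma'\tau$, canonize $\tau x$ under $\Gamma'$. Take the least result, and merge the cosets of elements which take $x$ to it. The list of results depends only on $\Gamma x$, so this canonizes $x$ under $\Gamma$.
- **(R2)** To canonize a pair $(x_1,x_2)$, first canonize $x_1$, obtaining a coset $\Delta\rho$ with $\Delta$ the stabilizer of $x_1^*$. Then canonize $\rho x_2$ under $\Delta$.

To *split* a $\Gamma$-invariant subspace $W$ of dimension $w\ge n_0$, apply Lemma 3.3 to the action of $\Gamma$ on $M\cap W$, and then apply (R1) to the stabilizer $\Gamma'$ of the resulting subspace. This gives $2^{O(w)}$ problems for $\Gamma'$, together with a $\Gamma'$-invariant orthogonal decomposition $W=W_1\oplus W_2$ into parts of dimension at most $2w/3$.

**Lemma 3.4.** *Let $W,W'$ be $\Gamma$-invariant subspaces. A linear map $F:W'\to W$ can be canonized fast under the action $F\mapsto\gamma F\gamma^{-1}$.*

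*Proof.* If both dimensions are less than $n_0$, apply (R1) to the pointwise stabilizer of $W+W'$, which fixes $F$. Otherwise split the larger subspace. The map $F$ becomes a pair of blocks, which we canonize recursively by (R2). Splitting a subspace of dimension $w$ produces $2^{O(w)}$ calls, in each of which this dimension is at most $2w/3$. The total number of calls is thus $2^{O(\dim W+\dim W')}$. ∎

**Theorem 3.5.** *A finite coloured set of vectors can be canonized fast under a given group.*

*Proof.* We solve a more general problem. A *label* is a pair $(c,\Theta\rho)$, where $c$ is a string and $\Theta\rho$ is a coset in $\mathrm{Aut}(M)$. An element $\gamma$ sends this label to $(c,\Theta\rho\gamma^{-1})$. We canonize a set $X$ of $h$ labelled points in a $\Gamma$-invariant subspace $W$. A colour $c$ is represented by the label $(c,\Gamma)$ for the initial group $\Gamma$.

First consider a single label. The group $\Theta\times\Gamma\le\mathrm{Aut}(M\oplus M)$ acts on linear maps by $\rho\mapsto\theta\rho\gamma^{-1}$. Canonize $\rho$ under this group by Lemma 3.4. The result $\rho^*$ depends only on the double coset $\Theta\rho\Gamma$. So $(c,\Theta\rho^*)$ is a canonical label, and the required coset is the projection to $\Gamma$ of the computed one.

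If $\dim W<n_0$, apply (R1) to the pointwise stabilizer of $W$. All points are then fixed. We canonize their labels one after another by (R2), in the lexicographic order of the points.

Otherwise split $W=W_1\oplus W_2$, with the subgroup $\Gamma'$. For each $a$ in the projection of $X$ onto $W_1$, let
$$X_a:=\{u\in W_2:a+u\in X\},$$
with the inherited labels. Recursively canonize $X_a$ under $\Gamma'$, obtaining $X_a^*$ and a coset $\Lambda_a$. Let $\widehat X\subseteq W_1$ consist of the points $a$, where $a$ is labelled by the encoding of $X_a^*$ and the coset $\Lambda_a$.

For $\gamma\in\Gamma'$, we have $(\gamma X)_{\gamma a}=\gamma X_a$. This set has the same canonical form as $X_a$, and its coset is $\Lambda_a\gamma^{-1}$. So the map $X\mapsto\widehat X$ commutes with $\Gamma'$. It is injective, because $X_a=\rho^{-1}X_a^*$ for any $\rho\in\Lambda_a$. Hence a recursive canonization of $\widehat X$ also canonizes $X$, with the same coset.

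The sets $X_a$ have $h$ points in total, and $\widehat X$ has at most $h$ points. So there are at most $t(w)h$ calls for $\dim W=w$, where $t(w)\le2^{O(w)}t(\lfloor2w/3\rfloor)$. This gives $t(w)=2^{O(w)}$. The recursion has depth $O(\log n)$, and each level adds at most $h$ points and cosets to the encoding. Thus every call is fast. ∎

## 4 Main algorithm

We can now state the main result. For a Gram matrix $Q$, we write $(\mathbb Z^n,Q)$ for the lattice $\mathbb Z^n$ with the inner product given by $Q$.

**Theorem 4.1.** *Given a lattice $L$ of rank $n$ and bit length $b$, one can deterministically compute, in time $2^{O(n)}b^{O(1)}$, a canonical form $Q(L)$, an isomorphism $L\to(\mathbb Z^n,Q(L))$, and generators of $\mathrm{Aut}(L)$. In particular, lattice isomorphism can be decided within this time.*

We first record a consequence.

**Corollary 4.2.** *Congruence of two finite subsets of Euclidean space $\mathbb Q^d$ can be decided in time $2^{O(d)}$ times a polynomial in the input length.*

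*Proof.* Move the centroid of each set to the origin, and let $L$ be the lattice generated by the set, of rank $r\le d$. Map the set into $(\mathbb Z^r,Q(L))$ by Theorem 4.1. Canonize its image under the automorphism group of this lattice by Theorem 3.5. Two sets are congruent exactly when they yield the same matrix and the same canonical set. ∎

*Proof of Theorem 4.1.* The algorithm is recursive. It returns $Q(L)$ and the coset of all isomorphisms $L\to(\mathbb Z^n,Q(L))$.

A *frame* of $L$ consists of a Gram matrix $Q$ and a coset $\Gamma\sigma$, where $\Gamma\le\mathrm{Aut}(\mathbb Z^n,Q)$ and $\sigma$ is a linear isometry from $V$ onto $(\mathbb Q^n,Q)$. A frame need not map $L$ onto $\mathbb Z^n$. We construct a nonempty family of frames which is *invariant*: for every isomorphism $\phi:L'\to L$, the frames of $L'$ are exactly those of $L$ composed with $\phi$.

1. If $n<n_0$, take one frame for each ordered basis of $V$ contained in $\mathrm{Vor}(L)$. Here $Q$ is the Gram matrix of the basis, $\sigma$ is its coordinate map, and $\Gamma$ is trivial. Go to Step 3.

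2. Otherwise compute $\mathcal F(L)$. For each $B\in\mathcal F(L)$, call the algorithm on $L\cap B$, obtaining $Q_1$ and $\Gamma_1\sigma_1$. Then construct one frame as follows.

   a) If $B$ is balanced, call the algorithm also on $\pi_B(L)$, obtaining $Q_2$ and $\Gamma_2\sigma_2$. The frame is $Q_1\oplus Q_2$ with the coset $(\Gamma_1\times\Gamma_2)(\sigma_1\oplus\sigma_2)$.

   b) If $B$ is rigid, let $d=\dim B$ and let $p$ be the orthogonal projection onto $B$. Form the set
   $$P:=\{(\sigma_1p(y),\sigma_1p(z)):y,z\in X_B\}\subseteq\mathbb Q^d\oplus\mathbb Q^d,$$
   where the displayed point has colour $\langle y,z\rangle$. The colours are well defined by Lemma 2.2. Canonize $P$ under the diagonal action of $\Gamma_1$. This gives $P^*$ and the coset $\Gamma_3\sigma_3\subseteq\Gamma_1\sigma_1$ of all maps which produce $P^*$ in place of $P$.

   The pair $(Q_1,P^*)$ defines a lattice $M^*$, generated by $\mathbb Z^d$ and one vector $x_a$ for each $(a,a)\in P^*$. We prescribe $\langle x_a,u\rangle=\langle a,u\rangle$ for $u\in\mathbb Z^d$, let $\langle x_a,x_{a'}\rangle$ be the colour of $(a,a')$, and identify vectors at distance zero. These are the inner products among the vectors of $L\cap B$ and $X_B$. By Lemma 2.2, $M^*$ thus has rank $n$.

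   Every map in $\Gamma_3\sigma_3$ extends uniquely to an isometry from $V$ onto the span of $M^*$ which takes $X_B$ to the vectors $x_a$. Likewise, $\Gamma_3$ extends to a group of automorphisms of $M^*$. Choose a basis of $M^*$ by a fixed rule from $(Q_1,P^*)$. Its Gram matrix and the extended coset form the frame.

3. For each frame $(Q,\Gamma\sigma)$, canonize the set $\sigma(\mathrm{Vor}(L))$ under $\Gamma$ by Theorem 3.5. This gives a set $X$ and all maps of $\Gamma\sigma$ which take $\mathrm{Vor}(L)$ onto $X$.

4. Take the lexicographically least pair $(Q,X)$, and collect the maps from all frames which yield it. Compute the Hermite normal form basis of the lattice generated by $X$. Output its Gram matrix with respect to $Q$ as $Q(L)$, and output the collected maps in this basis.

The family of frames is invariant. Indeed, $\mathcal F(L)$ and the sets $X_B$ are preserved by isomorphisms, and each recursive call returns all isomorphisms onto a canonical lattice. Hence the pair $(Q,X)$ in Step 4 depends only on the isomorphism class of $L$.

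Since $\mathrm{Vor}(L)$ generates $L$, every collected map is an isomorphism from $L$ onto the lattice generated by $X$. By invariance, the collected set is closed under composition with $\mathrm{Aut}(L)$. It is nonempty, so it is the set of all such isomorphisms. This proves correctness, and the coset yields generators of $\mathrm{Aut}(L)$.

A call of rank $n$ makes $2^{O(n)}$ recursive calls, each of rank at most $2n/3$. There are thus $2^{O(n)}$ calls in total. The remaining work in each call is fast by Theorems 2.6 and 3.5. Appendix C shows that all numbers have length $2^{o(n)}b$, which completes the time bound. ∎

## 5 Conclusions

We have shown that isomorphism, canonical forms and automorphism groups of lattices can be computed in single-exponential time, as is the case for shortest and closest vectors. We have made no attempt to optimize the constant in the exponent. It is large, and the result has no bearing on concrete cryptographic parameters.

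Our algorithm uses exponential space, while that of Haviv and Regev needs only polynomial space. It would be interesting to reduce the space while keeping the time $2^{O(n)}$. Another question is whether Corollary 4.2 extends to points with algebraic coordinates, which need not generate a lattice.

## A Additions to Section 2

*Proof of Lemma 2.3.* Write $t_{xy}$ for the inner product of vectors $x,y$ of the code. We use the fact that a symmetric matrix $H$ satisfies
$$(\operatorname{tr}H)^2\le\operatorname{rank}H\cdot\sum_{x,y}H_{xy}^2.$$

a) Let $G_i$ be the Gegenbauer polynomials for dimension $n$, normalized by $G_i(1)=1$. Each matrix $(G_i(t_{xy}))$ is positive semidefinite, and
$$tG_i=(1-\beta_i)G_{i+1}+\beta_iG_{i-1},\qquad\beta_i=\frac{i}{2i+n-2}\le\frac12;$$
see [7]. Put $j:=\lceil16\alpha^2n\rceil$ and $q:=G_j+4\alpha G_{j-1}$. Since $16\alpha^2\le1/2$, we have $\beta_j\ge8\alpha^2$.

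In the Gegenbauer expansion of $(t-2\alpha)q(t)$, the coefficient of $G_j$ is $4\alpha(1-\beta_{j-1})-2\alpha\ge0$. That of $G_{j-1}$ is $\beta_j-8\alpha^2\ge0$, and the others are also nonnegative. Thus both $q(t)$ and $(t-2\alpha)q(t)$ give positive semidefinite matrices, and so
$$\sum_{x,y}(t_{xy}-2\alpha)\,q(t_{xy})^2\ge0.$$
For $x\ne y$, we have $t_{xy}-2\alpha\le-\alpha$. It follows that $\alpha\sum_{x,y}q(t_{xy})^2\le Nq(1)^2$.

The matrix $(q(t_{xy}))$ has trace $Nq(1)$. Its rank is at most $\binom{n+j}{j}$, since $q$ has degree $j$. Therefore
$$N\le\alpha^{-1}\binom{n+j}{j}\le\alpha^{-1}\Big(e+\frac{e}{16\alpha^2}\Big)^j\le\alpha^{-2j-1},$$
and $2j+1\le32\alpha^2n+3$.

b) For a fixed $x$, let $s_x=\sum t_{xy}^2$, $\ell_x=\sum|t_{xy}|$ and $u=\sum|t_{xy}|\,y$, where the sums range over all $y$ with $t_{xy}<0$. Then
$$s_x^2=\langle u,x\rangle^2\le|u|^2\le s_x+\alpha\ell_x^2,$$
whence $s_x\le1+\sqrt\alpha\,\ell_x$. Since $\sum_{x,y}t_{xy}\ge0$, we also have $\sum_x\ell_x\le N+\alpha N^2$. The Gram matrix has rank at most $n$, so
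$$\frac{N^2}{n}\le\sum_{x,y}t_{xy}^2\le N+\alpha^2N^2+\sum_xs_x\le3N+2\alpha^{3/2}N^2\le3N+\frac{N^2}{2n}.$$
This gives $N\le6n$. ∎

## B Additions to Section 3

We use Jordan's theorem in the following form [15, Theorem 14.12]. Every finite subgroup of $GL_u(\mathbb C)$ has an abelian subgroup of index at most $J(u)$, where $\log J(u)=O(u^2/\log(u+1))$. We also use the inequality $o\le2\varphi(o)^2$ for Euler's function.

*Proof of Lemma 3.2.* If $Y$ is isotypic for $N\le GL(Y)$, then the irreducible constituents of $Y\otimes\mathbb C$ are Galois conjugate. They are therefore all faithful, and they have a common dimension $u(N)$. In particular, the centre of $N$ is cyclic, of order at most $2w^2$.

*The index of $N_0$.* Let $E$ be a complex irreducible constituent for $G$. Central elements of $G$ act on $E$ as scalars. So for $g\in N_1$ and $h\in N_2$, we have $hgh^{-1}=\chi_g(h)g$ in $\mathrm{End}(E)$, where $\chi_g$ is a linear character of $N_2$. As $E$ is faithful, $g\mapsto\chi_g$ is a homomorphism with kernel $N_0$. Eigenvectors belonging to distinct characters are linearly independent. Hence $|N_1:N_0|\le\dim\mathrm{End}(E)\le w^2$.

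*A bound for centralizers.* Let $N$ be normal in $G$, let $Y$ be isotypic for $N$, and put $u=u(N)$. We claim that
$$|G:C_G(N)|\le w\,J(u)\,(2w^4)^u.\tag{2}$$
Fix a complex irreducible constituent $U$ for $N$. The subgroup $G_1$ which preserves its isomorphism type has index at most $w$. It acts by conjugation on the summand $\mathrm{End}(U)$ of the algebra spanned by $N$. Since $U$ is faithful, the kernel of this action is $C_G(N)$. Thus $G_1/C_G(N)$ embeds in $PGL_u(\mathbb C)$.

Lift this group to a finite subgroup of $SL_u(\mathbb C)$, and take an abelian subgroup of index at most $J(u)$. The latter is diagonalizable, with characters $\chi_1,\dots,\chi_u$. Its image in $PGL_u(\mathbb C)$ embeds in the product of the cyclic images of the characters $\chi_i/\chi_1$. Every value of $\chi_i/\chi_1$ is an eigenvalue of conjugation by an element of $G$ on $\mathrm{End}(Y)$, which is a rational space of dimension at most $w^2$. So each of these cyclic groups has order at most $2w^4$. This proves (2).

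For $u\le\sqrt w$, the right side of (2) is $2^{O(w/\log w)}$.

*Conclusion.* The groups $N_0$ and $N_2$ commute. A complex irreducible constituent for $N_0\times N_2$ is a tensor product, so $u(N_0)u(N_2)\le w$. If $u(N_2)\le\sqrt w$, we are done by (2). Otherwise $u(N_0)\le\sqrt w$. As $N_0$ is normal in $G$, the group $C:=C_G(N_0)$ then has index $2^{O(w/\log w)}$.

The group $N_1$ is generated by $N_0$ and at most $2\log w$ further elements. For such an element $h$ and for $c\in C$, the elements $h$ and $chc^{-1}$ act in the same way on $N_0$ by conjugation. So $chc^{-1}$ lies in a fixed coset of $N_1\cap C$. The order of $N_1\cap C$ is at most $|N_1:N_0|$ times the order of the centre of $N_0$, and so at most $2w^4$. Consequently,
$$|C:C_G(N_1)|\le(2w^4)^{2\log w},$$
and $C_G(N_1)$ has index $2^{O(w/\log w)}$ in $G$. ∎

## C Additions to Section 4

It remains to bound the lengths of numbers. Call an operation *moderate* if it multiplies the lengths of the numbers in its data by at most a polynomial in $n$. Forming orthogonal complements, projections, intersections with a lattice and Hermite bases are moderate operations.

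Procedure 2.4 as a whole is moderate. To see this, scale the Gram matrix to be integral, and let $\ell\ge1$ be the largest length of a basis vector. The subspace $A$ is enlarged only by projections of lattice vectors. Their components orthogonal to the current $A$ have length at most $\ell$, because $\lambda\le\ell$ and $\lambda_1(\pi_A(L))\le\ell$. Hence $\det(L\cap A)\le\ell^n$ throughout. A reduced basis of $L\cap A$ therefore has length $n^{O(1)}b$. The same bound holds for $\pi_A$, for the vectors of $S$, and for the output subspaces.

Group elements do not grow under repeated multiplication. An isomorphism between two given lattices maps each basis vector to a vector of the same length, so its matrix has moderate size however it was computed.

Computing isotypic components is moderate too. The projection onto a component for a group $G$ has the form $|G|^{-1}\sum_{g\in G}a_g\,g$, with integers $|a_g|\le n^{O(1)}$. Moreover $|G|\le2^{O(n^2)}$, since an automorphism is determined by the images of a basis of the span chosen among the relevant vectors.

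Lemma 3.3 nests $O(\log n)$ moderate operations. The recursions of Lemma 3.4 and Theorem 3.5 nest $O(\log n)$ applications of that lemma. The main recursion has depth $O(\log n)$,and at each level the returned Gram matrix is obtained from those of the recursive calls, and from group elements, by moderate operations. All numbers therefore have length $n^{O(\log^2n)}b=2^{o(n)}b$.
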